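\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ff}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
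\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{}
\numberwithin{equation}{section}

\title{A Riemann--Hilbert correspondence for smooth singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify germs of smooth singular foliations along an embedded leaf $W$, with no assumption on $W$ or on the transverse model $\tau$. They correspond to principal bundles over $W$ for a finite-dimensional Lie group $G(\tau)$. This extends the Riemann--Hilbert correspondence of Bischoff, del Pino and Witte from foliations of $b^{k+1}$-type to all singular foliations. For general models only a formal classification was available, due to Fischer and Laurent-Gengoux.

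Our second main result is that every compact subgroup of $G(\tau)$ lifts to a linearisable action by symmetries of $\tau$. We deduce that: (1) the classification reduces to representations of $\pi_1(W)$, for all $W$, exactly when $\tau$ contains no non-zero periodic vector field; (2) a singular foliation is smoothly linearisable around any embedded leaf with compact holonomy group; (3) a germ of singular foliation whose isotropy Lie algebra is compact semisimple is smoothly linearisable.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $W$ be an embedded leaf of a foliation on a manifold $M$. If the foliation is regular, its germ along $W$ is determined by the holonomy representation of $\pi_1(W)$. Bischoff, del Pino and Witte \cite{BPW23,BPW25}, and independently Francis \cite{Fra23} in codimension one, found a family of singular foliations for which the same is true. These are the foliations of \emph{$b^{k+1}$-type}, which generalise the $b^{k+1}$-tangent bundles of Scott \cite{Sco16}. Locally they are spanned by the coordinate vector fields along $W$ and by all vector fields vanishing to order $k+1$ on $W$. For $k\geq1$ and $W$ of codimension $l$, their germs along $W$ are classified by
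\begin{equation}\label{eq:BPW}
\Hom(\pi_1(W),G_{k,l})/G_{k,l},\qquad G_{k,l}=J^k\Diff(\rr^l,0).
\end{equation}

The proof uses that such a foliation is determined by a finite jet along $W$. A general singular foliation is not determined even by its infinite jet. Fischer and Laurent-Gengoux \cite{FLG24} classified the infinite jets and left the smooth problem open. In this article we solve the smooth problem.

\subsection{Transverse models}
A \textbf{singular foliation} is a locally finitely generated, involutive subsheaf of modules $\ff\subset\X_M$. Write $V=\rr^l$, let $\X$ be the module of germs at $0$ of smooth vector fields on $V$, and let $\m$ be the ideal of germs of functions vanishing at $0$.

\begin{definition}
A \textbf{transverse model} is a finitely generated involutive submodule $\tau\subset\m\X$. Its \textbf{isotropy Lie algebra} is $\g=\tau/\m\tau$.

A singular foliation $\ff$ has transverse model $\tau$ along a leaf $W$ if, near each point of $W$, the triple $(M,W,\ff)$ is isomorphic to $(U\times V,U\times\{0\},TU\times\tau)$, with $U\subset W$ open.
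\end{definition}

By the splitting theorem \cite{AS09,AZ14}, every embedded leaf has a transverse model, unique up to diffeomorphism. Foliations of $b^{k+1}$-type are those with $\tau=\m^{k+1}\X$. Throughout, $W$ is connected but need not be compact. Two germs of singular foliation along $W$, possibly in different ambient manifolds, are \textbf{isomorphic} if they are related by a germ of diffeomorphism which is the identity on $W$.

\begin{question}
Given $W$ and $\tau$, what are the isomorphism classes of germs along $W$ with transverse model $\tau$?
\end{question}

\subsection{Holonomy and Riemann--Hilbert}
Let $\Sym(\tau)$ be the group of germs of diffeomorphisms of $(V,0)$ preserving $\tau$. The time-one flows of time-dependent vector fields in $\tau$ generate a normal subgroup $\Inn(\tau)$. Those of vector fields in $\m\tau$ form a smaller normal subgroup $N$. We set
\[
\Out(\tau)=\Sym(\tau)/\Inn(\tau),\qquad G=G(\tau)=\Sym(\tau)/N.
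\]
The elements of $G$ are the \emph{holonomy transformations} of Androulidakis and Zambon \cite{AZ14}. We will see that $G$ is a Lie group of dimension $\dim\g$, whose group of components is $\Out(\tau)$ and may be uncountable. A foliation $\ff$ with transverse model $\tau$ defines a principal $G$-bundle $P(\ff)\to W$, its \emph{holonomy bundle}. Our first main result says that this is a complete invariant, subject to no constraint.

\begin{namedtheorem}[Theorem \ref{thm:RH}]
For every $W$ and every $\tau$, the assignment $\ff\mapsto P(\ff)$ is a bijection between:
\begin{itemize}
\item germs of smooth singular foliations along the leaf $W$ with transverse model $\tau$, up to isomorphism;
\item principal $G(\tau)$-bundles over $W$, up to isomorphism.
\end{itemize}
Moreover, every isomorphism of holonomy bundles is induced by an isomorphism of foliations.
\end{namedtheorem}

\subsection{Compact groups of holonomy transformations}
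The group $G$ does not act on $V$, since its elements are diffeomorphisms only modulo $N$. Our second main result removes this ambiguity over compact subgroups.

\begin{namedtheorem}[Theorem \ref{thm:lift}]
Every homomorphism from a compact Lie group $K$ to $G(\tau)$ lifts to a smooth action of $K$ on the germ $(V,0)$ by symmetries of $\tau$. The action is linear in suitable coordinates, and its infinitesimal generators belong to $\tau$.
\end{namedtheorem}

The module $\tau$ need not be closed in the $C^\infty$-topology, and we have no control over its relations. The proof needs neither, and it does not use the Nash--Moser method.

\subsection{Representations of the fundamental group}
Dividing $P(\ff)$ by the identity component $G^0$ gives a covering of $W$. Its monodromy is the \textbf{outer holonomy} $\pi_1(W)\to\Out(\tau)$, defined up to conjugation. Using both main results we determine exactly when a classification of the form \eqref{eq:BPW} holds. Call a germ of vector field \emph{periodic} if its time-one flow is the identity.

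\begin{namedtheorem}[Theorem \ref{thm:sharp}]
The outer holonomy gives a bijection between isomorphism classes of germs with transverse model $\tau$ and
\[
\Hom(\pi_1(W),\Out(\tau))/\Out(\tau),
\]
for every $W$, if and only if $\tau$ contains no non-zero periodic vector field.
\end{namedtheorem}

The condition holds for regular leaves, for all models without linear part, and for all leaves of codimension one. In particular, it recovers \eqref{eq:BPW} and classifies germs of hypersurface algebroids whose anchor degenerates to infinite order.

\subsection{Reeb stability}
The \textbf{holonomy group} $H\subset G$ of $W$ is the preimage of the image of the outer holonomy. It is the isotropy group of the holonomy groupoid of \cite{AS09} (Remark \ref{rem:AS}). For a regular leaf it is the usual holonomy group, with the discrete topology.

\begin{namedtheorem}[Theorem \ref{thm:Reeb}]
If $H$ is compact, then the germ of $\ff$ along $W$ is isomorphic to the linear model $Q\times_HV$, where $Q$ is a connected component of $P(\ff)$. If $W$ is also compact, it has arbitrarily small saturated neighbourhoods.
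\end{namedtheorem}

We also obtain a normal form around every leaf with finite fundamental group (Corollary \ref{cor:finite}), and a smooth Levi theorem for compact semisimple subalgebras of $\g$ (Corollary \ref{cor:Levi}).

\subsection*{Relation to other work}
The closest result to Theorem \ref{thm:RH} is that of Fischer and Laurent-Gengoux \cite{FLG24}. They classify formal singular foliations along a leaf by an outer holonomy and a finite-dimensional principal bundle, and the form of our answer is modelled on theirs. They suggest that their results should extend under analyticity or compactness assumptions. We need no such assumption, but the structure group has to be the smooth one: Examples \ref{ex:flat} and \ref{ex:spiral} show that the two classifications differ. Earlier, Laurent-Gengoux and Ryvkin \cite{LGR21} proved formal triviality and formal Levi theorems around simply connected leaves. The article \cite{BPW25} refines \eqref{eq:BPW} to statements about moduli spaces and isotopy classes, which we do not attempt to generalise.

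The maps $\varphi_a$ used below are the path-holonomy bi-submersions of Androulidakis and Skandalis \cite{AS09}. Debord \cite{Deb13} proved that holonomy groups are Lie groups by bounding the periods of orbits from below. Proposition \ref{prop:Lie} is a version of her theorem, and we use her idea a second time in Proposition \ref{prop:soft}.

Androulidakis and Zambon \cite{AZ14} posed the problem of extending Reeb stability to singular foliations. They showed that $\ff$ comes from a Hausdorff Lie groupoid which is proper at a point of $W$ if and only if $H$ is compact \emph{and} $\ff$ is linearisable. Theorem \ref{thm:Reeb} shows that the second condition follows from the first. Linearisation was known for proper Lie groupoids \cite{Zun06,CS13}, and Reeb stability for singular Riemannian foliations is treated in \cite{MSS26}. Corollary \ref{cor:Levi} is the analogue for singular foliations of theorems of Conn \cite{Con85} and Monnier--Zung \cite{MZ04} on Poisson structures and Lie algebroids. Its formal counterpart goes back to Cerveau \cite{Cer79}.

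The proof of Theorem \ref{thm:lift} draws on the averaging methods of Bochner \cite{Boc45} and Grove--Karcher--Ruh \cite{GKR74}. It also uses Kuranishi's device \cite{Kur65} of solving part of an equation and then showing that the remainder vanishes.

\subsection*{Structure of the article}
Section \ref{sec:examples} contains examples, and can be read using only the statements above.

In Section \ref{sec:group} we construct the Lie group $G$ and prove an extension property for families in $N$.

In Section \ref{sec:RH} we define the holonomy bundle and prove the Riemann--Hilbert correspondence.

In Section \ref{sec:compact} we lift compact groups of holonomy transformations.

In Section \ref{sec:normal} we combine these results to obtain the classification by representations and the normal forms. The sheaf theory we need is collected in Appendix \ref{sec:sheaves}.

\section{Hypersurface algebroids and other examples}\label{sec:examples}
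In this section we apply Theorem \ref{thm:sharp} to specific models. The hypothesis of that theorem holds whenever all elements of $\tau$ have zero linear part. Indeed, if $\phi_t$ is a periodic flow with $D\phi_t(0)=1$, then $\int_0^1\phi_t\,dt$ is a $\phi$-invariant germ of diffeomorphism, so $\phi_t=\id$.

\subsection{Foliations of $b^{k+1}$-type}
Let $\tau=\m^{k+1}\X$ with $k\geq1$. Every germ of diffeomorphism of $(V,0)$ preserves $\tau$, and inner symmetries have the same $k$-jet as the identity. Conversely, if $g$ has the $k$-jet of the identity, then the isotopy $\id+t(g-\id)$ is generated by a time-dependent vector field in $\tau$. Hence $\Out(\tau)=G_{k,l}$, and we recover \eqref{eq:BPW}.

\subsection{Hypersurface algebroids of any order}
A \emph{hypersurface algebroid} \cite{BPW23} is a Lie algebroid whose anchor is an isomorphism away from a hypersurface $W$ and has image $TW$ along $W$. Its anchor is injective on sections. It is therefore the same thing as a singular foliation with transverse model $\inp{F\partial_x}$, where $F$ has an isolated zero at $0\in\rr$. The papers \cite{BPW23,BPW25,Fra23} treat zeros of finite order. Since a non-zero vector field on a line is never periodic, we obtain:

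\begin{corollary}
Let $F$ be any germ with an isolated zero at $0$. Germs of hypersurface algebroids along $W$ with transverse model $\inp{F\partial_x}$ are classified by conjugacy classes of homomorphisms $\pi_1(W)\to\Out(\inp{F\partial_x})$.
\end{corollary}

\begin{example}\label{ex:flat}
Let $F=e^{-1/x^2}$ and $\tau=\inp{F\partial_x}$. A germ $g$ preserves $\tau$ if and only if $x^{-2}-g(x)^{-2}$ is smooth, that is, $g=\pm x+O(x^3)$.

Along a flow $g_t$ in $\tau$, the function $F\circ g_t$ is a smooth multiple of $F$ (Lemma \ref{lem:flow}), so inner symmetries have the form $x+Fc$ with $c$ smooth. Conversely, $F(x+tFc)$ is a unit times $F$, so the isotopy $x+tFc$ is generated by a vector field in $\tau$. Therefore
\[
\Out(\tau)=\{\pm x+O(x^3)\}\,/\,\{x+Fc\}.
\]
Now consider, on $S^1\times\rr$ with $S^1=\rr/\mathbb{Z}$, the algebroids
\[
\inp{\partial_\theta,\ F\partial_x}\qquad\text{and}\qquad\inp{\partial_\theta+e^{-1/|x|}\partial_x,\ F\partial_x}.
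\]
They have the same transverse model and the same infinite jet along $S^1$. The outer holonomy of the second is the time-one flow of $\pm e^{-1/|x|}\partial_x$, which is not of the form $x+Fc$. Hence they are not isomorphic.
\end{example}

\subsection{Leaves diffeomorphic to a sphere}
The formal classification can also list foliations which do not occur with the given smooth model.

\begin{example}\label{ex:spiral}
On $\rr^2$, with polar coordinates $(r,\theta)$, let
\[
\tau_0=\inp{\partial_\theta},\qquad\tau=\inp{\partial_\theta+e^{-1/r^2}r\partial_r}.
\]
These models have the same Taylor expansion. Every oriented Euclidean plane bundle over $S^2$ carries a foliation with model $\tau_0$, whose leaves are the zero section and the circle bundles. This gives infinitely many non-isomorphic formal foliations along $S^2$.

On the other hand, $r$ is strictly monotone along every non-constant orbit of an element of $\tau$. Hence $\tau$ contains no non-zero periodic vector field, and the only germ along $S^2$ with transverse model $\tau$ is the product.

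The model $\tau$ is not linearisable, and $G(\tau)^0\cong\rr$. So compactness cannot be dropped from Theorem \ref{thm:Reeb}, even when $W$ is a point.
\end{example}

\section{The group of holonomy transformations}\label{sec:group}
We first set up notation for families of symmetries (Subsection \ref{ssec:families}) and write small families as pointwise flows (Subsection \ref{ssec:exp}). We then construct the Lie group $G$ (Subsection \ref{ssec:Lie}) and prove the extension property on which the classification rests (Subsection \ref{ssec:soft}).

\subsection{Admissible families}\label{ssec:families}
Fix $X_1,\dots,X_r\in\tau$ whose classes form a basis of $\g$, and identify $\g=\rr^r$. By Nakayama's lemma they generate $\tau$. We choose compactly supported representatives, and write
\[
X(x):\g\to V,\qquad X(x)a=\sum_ia_iX_i(x).
\]
The class in $\g$ of the vector field $x\mapsto X(x)c(x)$ is $c(0)$. In particular, for a smooth germ $c$,
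\begin{equation}\label{eq:minimal}
X(x)c(x)\equiv0\quad\Longrightarrow\quad c(0)=0.
\end{equation}
For $a\in\g$, let $\varphi_a$ be the time-one flow of $x\mapsto X(x)a$.

\begin{definition}
Let $U$ be a manifold. An \textbf{admissible family} over $U$ is a germ along $U\times\{0\}$ of a smooth map $(u,x)\mapsto g_u(x)\in V$, with $g_u(0)=0$, such that $(u,x)\mapsto(u,g_u(x))$ is a germ of diffeomorphism preserving $TU\times\tau$.
\end{definition}

Admissible families form a sheaf of groups $\A$ on $U$. A smooth family of germs of diffeomorphisms of $(V,0)$ is admissible if and only if there are smooth maps $C(u,x)\in\GL(\g)$ and $\omega(u,x)\in\Hom(T_uU,\g)$ with
\begin{equation}\label{eq:admissible}
Dg_u(x)^{-1}X(g_u(x))=X(x)C(u,x),\qquad\partial_ug_u(x)=X(g_u(x))\,\omega(u,x).
\end{equation}
Locally in $u$ this restates the definition. By \eqref{eq:minimal}, $C(u,0)$ is necessarily the automorphism of $\g$ induced by $g_u^*$. Local choices of $C$ and $\omega$ can therefore be patched with a partition of unity. It follows from \eqref{eq:admissible} that admissible families pull back along smooth maps of parameter manifolds.

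\begin{lemma}\label{lem:flow}
Let $c(t,u,x)\in\g$ be smooth near $[0,1]\times U\times\{0\}$. The flow $g_{t,u}$ of the time-dependent vector field $Y_{t,u}=X\,c(t,u,\cdot)$ is an admissible family in $(t,u)$.
\end{lemma}
\begin{proof}
By involutivity, $[Y_{t,u},X_i]=\sum_j\Lambda_{ji}X_j$ for a smooth matrix $\Lambda(t,u,x)$. Hence $\partial_t(g_t^*X)=(g_t^*X)(\Lambda\circ g_t)$. It follows that $g_t^*X=XC_t$, where $C_t$ is the invertible solution of $\partial_tC=C\,(\Lambda\circ g_t)$ with $C_0=1$. The variation of constants formula gives
\[
\partial_ug_t=Dg_t\int_0^tg_s^*(\partial_uY_s)\,ds=(X\circ g_t)\,C_t^{-1}\int_0^tC_s\,(\partial_uc\circ g_s)\,ds.
\]
Finally, $\partial_tg_t=(Xc)\circ g_t$. This proves \eqref{eq:admissible}.
\end{proof}

In particular $a\mapsto\varphi_a$ is admissible, and the formula in the proof gives a smooth matrix $J$, defined near $\g\times\{0\}$, with
\begin{equation}\label{eq:J}
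\partial_a\varphi_a(x)=X(\varphi_a(x))\,J(a,x),\qquad J(0,x)=1.
\end{equation}

\subsection{Pointwise flows}\label{ssec:exp}
For a smooth germ $a(u,x)\in\g$ along $U\times\{0\}$, define
\[
\Exp(a)_u(x)=\varphi_{a(u,x)}(x).
\]
We omit $u$ when $U$ is a point.

\begin{lemma}\label{lem:log}
Let $g_{u,p}$ be an admissible family over a neighbourhood of $U\times\{0\}$ in $U\times\rr^m$, with $g_{u,0}=\id$. Then, near $U\times\{0\}$, we have $g=\Exp(\alpha)$ for a smooth $\alpha(u,p,x)$ with $\alpha(u,0,x)=0$. Moreover, $\partial_p\alpha(u,0,0)\,\dot p$ is the class in $\g$ of the vector field $\frac{d}{dt}\big|_{0}\,g_{u,t\dot p}$.
\end{lemma}
\begin{proof}
Write $\partial_pg=(X\circ g)\,\omega$. For fixed $(u,p,x)$, solve
\[
\dot a=J(a,x)^{-1}\omega(u,tp,x)\,p,\qquad a(0)=0.
\]
The solution is zero for $p=0$, so it exists up to time $1$ for small $p$. By \eqref{eq:J}, both $\varphi_{a(t)}(x)$ and $g_{u,tp}(x)$ solve $\dot y=X(y)\,\omega(u,tp,x)\,p$ with $y(0)=x$. They agree, and we set $\alpha=a(1)$. Differentiating $g=\Exp(\alpha)$ at $p=0$ proves the last claim.
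\end{proof}

Applied to $(a,b)\mapsto\varphi_a\varphi_b$, the lemma gives a smooth map $\mu$, defined near the origin, with
\begin{equation}\label{eq:mu}
\varphi_a\varphi_b(x)=\varphi_{\mu(a,b,x)}(x),\qquad\mu(a,b,0)=a+b+O(|a|^2+|b|^2).
\end{equation}

\begin{lemma}\label{lem:Exp}
Let $a$ and $b$ be smooth $\g$-valued germs along $U\times\{0\}$.
\begin{enumerate}
\item $\Exp(a)$ is admissible, and $D\Exp(a)_u(0)=D\varphi_{a(u,0)}(0)$.
\item $\Exp(a)^{-1}=\Exp(a')$ with $a'(u,0)=-a(u,0)$.
\item If $a(u,0)$ and $b(u,0)$ are small, then $\Exp(a)\Exp(b)=\Exp(c)$, with $c(u,0)=\mu(a(u,0),b(u,0),0)$.
\item If $a(u,0)$ is small, then $\Exp(a)=\id$ if and only if $X(x)a(u,x)\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The formula for the derivative holds because every $\varphi_a$ fixes $0$. Hence $g_t=\Exp(ta)$ is a family of germs of diffeomorphisms. By \eqref{eq:J} it is the flow of $Xc_t$, where $c_t=(J(ta,\cdot)a)\circ g_t^{-1}$. Now apply Lemma \ref{lem:flow}.

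(2) Take $a'=-a\circ\Exp(a)^{-1}$.

(3) Take $c(u,x)=\mu\big(a(u,\Exp(b)_u(x)),b(u,x),x\big)$.

(4) A flow preserves its own generator. So for $a\in\g$ and $x$ small,
\begin{equation}\label{eq:period}
\varphi_a(x)-x=\Big(\int_0^1D\varphi_{ta}(x)\,dt\Big)X(x)a=(1+O(|a|))\,X(x)a.
\end{equation}
The matrix in front is invertible, which proves the claim.
\end{proof}

\subsection{The Lie group structure}\label{ssec:Lie}
We take as our working definition
\[
N=\{\Exp(a):a(0)=0\}.
\]
This is a subgroup of $\Sym(\tau)$ by Lemma \ref{lem:Exp}. Remark \ref{rem:intrinsic} shows that it is the group described in the introduction.

\begin{proposition}\label{prop:Lie}
The subgroup $N$ is normal. The quotient $G=\Sym(\tau)/N$ has a Lie group structure with $T_1G=\g$ and exponential map $a\mapsto[\varphi_a]$. Moreover:
\begin{enumerate}
\item $[\Exp(a)]=\exp(a(0))$ whenever $a(0)$ is small;
\item $\Ad_{[g]}$ is the automorphism of $\g$ induced by $g_*$;
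\item $\varrho([g])=Dg(0)$ defines a smooth representation $\varrho:G\to\GL(V)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $g\in\Sym(\tau)$. By Lemma \ref{lem:log}, $g\varphi_ag^{-1}(x)=\varphi_{\alpha(a,x)}(x)$ with $\alpha(0,x)=0$, and $\partial_a\alpha(0,0)$ is induced by $g_*$. Then $g\Exp(a)g^{-1}=\Exp(c)$ with $c(x)=\alpha(a(g^{-1}x),x)$. Hence $N$ is normal.

Put $\nu(a,b)=\mu(-a,b,0)$. By \eqref{eq:mu}, $\nu(a,\cdot)$ is injective on a fixed small ball for all small $a$. By Lemma \ref{lem:Exp}, for $a(0)$ and $b(0)$ small,
\begin{equation}\label{eq:quotient}
\Exp(a)^{-1}\Exp(b)=\Exp(c),\qquad c(0)=\nu(a(0),b(0)).
\end{equation}
If $\Exp(a)=\Exp(b)$, then $c(0)=0$ by Lemma \ref{lem:Exp}(4) and \eqref{eq:minimal}. Taking $a=b$ constant gives $\nu(a,a)=0$. Thus $\nu(a,b)=0$ if and only if $a=b$, and $\Exp(a)=\Exp(b)$ implies $a(0)=b(0)$.

In particular, for $c(0)$ small, $\Exp(c)\in N$ if and only if $c(0)=0$. Using \eqref{eq:quotient} again, we find that $[\Exp(a)]=[\Exp(b)]$ if and only if $a(0)=b(0)$.

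Therefore $a\mapsto[\varphi_a]$ is injective near $0$. In this chart, multiplication is $\mu(a,b,0)$, inversion is $-a$, and conjugation by $[g]$ is $\alpha(a,0)$. All are smooth, so the chart extends to a unique Lie group structure on $G$ \cite[Ch.~III, \S1, Prop.~18]{Bou}. The curves $t\mapsto[\varphi_{ta}]$ are one-parameter subgroups, which identifies the exponential map. Claims (1) and (2) have been proved along the way, and (3) follows from Lemma \ref{lem:Exp}(1).
\end{proof}

Let $\G$ be the sheaf of smooth $G$-valued maps on a manifold $U$.

\begin{proposition}\label{prop:exact}
The formula $q(g)(u)=[g_u]$ defines a morphism $q:\A\to\G$ which is surjective on stalks. Its kernel $\N$ consists of the families which are locally of the form $\Exp(a)$ with $a(u,0)\equiv0$.
\end{proposition}
\begin{proof}
Near $u_0$, Lemma \ref{lem:log} gives
\begin{equation}\label{eq:local}
g_u=\Exp(\alpha)_u\circ g_{u_0},\qquad\alpha(u_0,x)=0.
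\end{equation}
Hence $[g_u]=\exp(\alpha(u,0))[g_{u_0}]$, which is smooth in $u$. If $q(g)=1$, then $g_{u_0}\in N$ and $\alpha(u,0)\equiv0$, so $g$ has the stated form by Lemma \ref{lem:Exp}(3). The converse is clear. Finally, a smooth map to $G$ is locally of the form $\exp(a(u))[g]$, and this lifts to $\varphi_{a(u)}\circ g$.
\end{proof}

\begin{remark}\label{rem:intrinsic}
Let $g_t$ be the flow of $Xc_t$. By Lemmas \ref{lem:flow} and \ref{lem:log}, $[g_t]$ is a smooth path in $G$ with right logarithmic derivative $c_t(0)$. So $[g_1]\in G^0$, and $g_1\in N$ if $c_t(0)\equiv0$. Conversely, the proof of Lemma \ref{lem:Exp}(1) writes each element of $N$ as such a flow with $c_t(0)\equiv0$.

Thus $N$ consists of the time-one flows of time-dependent vector fields in $\m\tau$. Since $G^0$ is generated by the $[\varphi_a]$, we also get $G^0=\Inn(\tau)/N$ and $G/G^0=\Out(\tau)$. By Proposition \ref{prop:exact}, the smooth maps into $G$ are those which lift locally to admissible families. So the Lie group $G$ does not depend on the chosen generators. The bracket of $\Lie(G)$ is opposite to the one induced by vector fields.
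\end{remark}

\subsection{Extending families}\label{ssec:soft}
A section of $\N$ can be written as $\Exp(a)$ in many ways, and the set of choices need not be convex. For the identity, however, Lemma \ref{lem:Exp}(4) shows that this set is closed under multiplication by functions. This is enough to patch.

\begin{proposition}\label{prop:soft}
Let $Z\subset U$ be compact and let $n$ be a section of $\N$ defined near $Z$. Then there is a germ $a$ along all of $U\times\{0\}$, with $a(u,0)\equiv0$, such that $n=\Exp(a)$ near $Z$.
\end{proposition}
\begin{proof}
Call a family \emph{exponential} over an open set if it equals $\Exp(a)$ there, with $a(u,0)\equiv0$. By Lemma \ref{lem:Exp}, the exponential families over a fixed open set form a group. Cover $Z$ by compact sets $Z_1,\dots,Z_m$ such that $n$ is exponential over an open set $U_j\supset Z_j$.

Suppose that $n'$ is exponential over $U$ and agrees with $n$ on an open set $O\supset Z_1\cup\dots\cup Z_{j-1}$. We start with $n'=\id$ and $O=\emptyset$. Over $U_j$, write $(n')^{-1}n=\Exp(c)$ with $c(u,0)\equiv0$. By Lemma \ref{lem:Exp}(4), $X(x)c(u,x)=0$ near $(O\cap U_j)\times\{0\}$.

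Choose a function $\chi(u)$ with compact support in $U_j$ and equal to $1$ near $Z_j$. Then $\Exp(\chi c)$ is exponential over $U$. It is the identity over $O$, because $X\chi c=0$ there. Hence $n'\Exp(\chi c)$ agrees with $n$ over $O$ and near $Z_j$. The claim follows by induction on $j$.
\end{proof}

In the terminology of Appendix \ref{sec:sheaves}, $\N$ has the \emph{extension property}. Consequently Lemma \ref{lem:lifting} applies to $q:\A\to\G$.

\section{The Riemann--Hilbert correspondence}\label{sec:RH}
In this section we define the holonomy bundle and show that it classifies germs along $W$. Structure groups act on the left on our principal bundles.

\subsection{Setup}
Let $\ff$ have transverse model $\tau$ along $W\subset M$.

\begin{definition}
A \textbf{transverse chart} over an open set $U\subset W$ is a germ along $U$ of a submersion $f:M\to V$, such that $f|_U=0$ and $\ff=f^{-1}\tau$. Here $f^{-1}\tau$ is generated by the vector fields which are $f$-related to elements of $\tau$.

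Two transverse charts are \textbf{equivalent at} $w\in W$ if $f'(y)=\varphi_{a(y)}(f(y))$ for $y\in M$ near $w$, where $a$ is smooth and $a(w)=0$.
\end{definition}

Transverse charts exist near each point of $W$. Choose a tubular projection $\pi$ onto $W$. For any transverse chart $f$, the map $(\pi,f)$ identifies $\ff$ with $TU\times\tau$. Hence any other transverse chart over $U$ has the form
\[
(g\cdot f)(y)=g_{\pi(y)}(f(y))
\]
for a unique $g\in\A(U)$, and every such map is a transverse chart.

\begin{lemma}
The charts $g\cdot f$ and $f$ are equivalent at $w$ if and only if $g_w\in N$.
\end{lemma}
\begin{proof}
If they are equivalent, restricting to $\pi^{-1}(w)$ shows that $g_w\in N$. If $g_w\in N$, then \eqref{eq:local} and Lemma \ref{lem:Exp}(3) give $g=\Exp(a)$ near $w$, with $a(w,0)=0$.
\end{proof}

Thus equivalence at $w$ is an equivalence relation. The group $G$ acts freely and transitively, by post-composition, on the set $P_w$ of classes, and
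\begin{equation}\label{eq:transition}
[g\cdot f]_w=q(g)(w)\,[f]_w.
\end{equation}

\begin{definition}
The \textbf{holonomy bundle} of $\ff$ is $P(\ff)=\bigsqcup_wP_w$, with the principal $G$-bundle structure for which the sections $w\mapsto[f]_w$ are smooth.
\end{definition}

This structure exists by \eqref{eq:transition}, and its definition does not involve $\pi$. An isomorphism of germs $\Phi$ induces the bundle isomorphism $[f]\mapsto[f\circ\Phi^{-1}]$.

\begin{theorem}\label{thm:RH}
Let $W$ be a connected manifold and $\tau$ a transverse model.
\begin{enumerate}
\item Every principal $G(\tau)$-bundle over $W$ is isomorphic to $P(\ff)$ for some germ $\ff$ along $W$ with transverse model $\tau$.
\item Every isomorphism $P(\ff)\to P(\ff')$ over $W$ is induced by an isomorphism of germs. The latter may be chosen to intertwine any given tubular projections.
\end{enumerate}
In particular, $\ff\mapsto P(\ff)$ is a bijection on isomorphism classes.
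\end{theorem}

\subsection{Surjectivity}
Present the given bundle by a cocycle $\gamma_{ij}$ on a countable open cover $\{U_i\}$. By Lemma \ref{lem:lifting}(2), it lifts to a cocycle $g_{ij}\in\A(U_i\cap U_j)$. We must realise this cocycle of germs on a manifold.

Let $E\to W$ be the vector bundle with linear trivialisations $\ell_{i,u}:E_u\to V$ related by $\ell_i=\varrho(\gamma_{ij})\ell_j$. Take a partition of unity $\chi_j$ subordinate to the cover. Define germs of maps $\Psi_i:U_i\times V\to E$ along $U_i\times\{0\}$ by
\[
\Psi_i(u,x)=\sum_j\chi_j(u)\,\ell_{j,u}^{-1}\big((g_{ji})_u(x)\big).
\]
The fibre derivative of $\Psi_i$ at $x=0$ is $\ell_{i,u}^{-1}$, so $\Psi_i$ is a germ of diffeomorphism. The cocycle identity gives $\Psi_i(u,(g_{ij})_u(x))=\Psi_j(u,x)$. Hence the submersions $f_i=\mathrm{pr}_V\circ\Psi_i^{-1}$ satisfy $f_i=g_{ij}\cdot f_j$.

Since $g_{ij}$ is admissible, $f_i^{-1}\tau$ and $f_j^{-1}\tau$ have the same germ at each point of $U_i\cap U_j$. These germs form a section over $W$ of the sheaf of singular foliations on $E$. It extends to a neighbourhood of $W$ (see Appendix \ref{sec:sheaves}). The resulting foliation has $W$ as a leaf and the $f_i$ as transverse charts. By \eqref{eq:transition}, its holonomy bundle has cocycle $\gamma_{ij}$. This proves (1).\hfill$\square$

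\subsection{Injectivity}
Let $\Theta:P(\ff)\to P(\ff')$ be an isomorphism, and fix tubular projections $\pi$ and $\pi'$. On a common cover, choose transverse charts $f_i$ and $f_i'$, and write $f_i=g_{ij}\cdot f_j$ and $f_i'=g_{ij}'\cdot f_j'$. Define $\gamma_i\in\G(U_i)$ by $[f_i']=\gamma_i\,\Theta[f_i]$. Then
\[
q(g_{ij}')=\gamma_i\,q(g_{ij})\,\gamma_j^{-1}.
\]
By Lemma \ref{lem:lifting}(3), the $\gamma_i$ have lifts $h_i\in\A(U_i)$ with $g_{ij}'h_j=h_ig_{ij}$. Define a germ $\Phi$ along $U_i$ by
\[
\pi'\circ\Phi=\pi,\qquad f_i'\circ\Phi=h_i\cdot f_i.
\]
These definitions agree on overlaps. They give a germ of local diffeomorphism which is the identity on $W$, and hence a germ of diffeomorphism. It sends $\ff$ to $\ff'$, because it pulls back transverse charts to transverse charts. The induced bundle map sends $\gamma_i[f_i]$ to $[f_i']$, so it equals $\Theta$. This completes the proof of Theorem \ref{thm:RH}.\hfill$\square$

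\section{Lifting compact groups}\label{sec:compact}
This section is devoted to the following result.

\begin{theorem}\label{thm:lift}
Let $\theta:K\to G(\tau)$ be a smooth homomorphism from a compact Lie group, and put $\rho=\varrho\circ\theta$. There is a germ of diffeomorphism $\psi$ of $(V,0)$, with $D\psi(0)=1$, such that
\[
\lambda_k=\psi\circ\rho_k\circ\psi^{-1}
\]
is an admissible family over $K$ and $[\lambda_k]=\theta(k)$ for all $k$. For $\xi\in\Lie(K)$, the generator $Y_\xi=\frac{d}{dt}\big|_0\lambda_{\exp t\xi}$ lies in $\tau$ and has class $d\theta(\xi)$ in $\g$.
\end{theorem}

We start from any lift $s$ of $\theta$ (Subsection \ref{ssec:approx}) and look for $\psi$ and $a$ satisfying
\begin{equation}\label{eq:goal}
\psi(\rho_kv)=s_k\,\varphi_{a(k,v)}(\psi(v)).
\end{equation}
This equation only relates values of the unknowns along a single orbit of $\rho$, and it involves no derivatives of them. We can therefore solve it one orbit at a time, in a Banach space, with $v$ as a parameter. We first solve an averaged system (Subsections \ref{ssec:cochains} and \ref{ssec:system}), and then show that its solution satisfies \eqref{eq:goal} (Subsection \ref{ssec:error}).

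\subsection{An approximate action}\label{ssec:approx}
By Lemma \ref{lem:lifting}(1), there is $s\in\A(K)$ with $q(s)=\theta$. Put $A_k=\Ad_{\theta(k)}$, and consider the admissible family
\[
S(k,a)=s_k\circ\varphi_a,\qquad(k,a)\in K\times\g.
\]
It satisfies $S(k,a)(0)=0$ and $DS(k,0)(0)=\rho_k$. By \eqref{eq:admissible} and Proposition \ref{prop:Lie}(2), there is a smooth matrix $C$ with
\begin{equation}\label{eq:C}
DS(k,a)(x)^{-1}X\big(S(k,a)(x)\big)=X(x)\,C(k,a,x),\qquad C(k,0,0)=A_k^{-1}.
\end{equation}

\begin{lemma}\label{lem:B}
There is a smooth $\g$-valued map $B(k,k',a_0,a_1,a_2,x)$, defined for all $k,k'\in K$ and all small $a_i$ and $x$, such that
\begin{gather}
S(kk',a_0)(x)=S(k,a_1)\,S(k',a_2)\,\varphi_B(x),\label{eq:B}\\
B=a_0-A_{k'}^{-1}a_1-a_2+O\big(|x|+\textstyle\sum_i|a_i|^2\big).\label{eq:Blin}
\end{gather}
\end{lemma}
\begin{proof}
Consider the admissible family $T=S(k',a_2)^{-1}S(k,a_1)^{-1}S(kk',a_0)$. Its restriction $T_0$ to $a_0=a_1=a_2=0$ is a section of $\N$ over the compact manifold $K\times K$. By Proposition \ref{prop:soft}, $T_0=\Exp(c)$ with $c(k,k',0)=0$. By Lemma \ref{lem:log}, $TT_0^{-1}=\Exp(\alpha)$, with $\alpha=0$ when all $a_i=0$. Lemma \ref{lem:Exp}(3) then gives $T=\Exp(B)$, with $B=0$ when $x$ and all $a_i$ vanish. This is \eqref{eq:B}. Taking classes in $G$, we find
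\[
\exp(B|_{x=0})=\exp(-a_2)\exp(-A_{k'}^{-1}a_1)\exp(a_0),
\]
which implies \eqref{eq:Blin}.
\end{proof}

\subsection{Cochains along an orbit}\label{ssec:cochains}
Fix a bi-invariant metric on $K$, its normalised Haar measure, and invariant norms on $V$ and $\g$. Let $\K^p(V)$ be the Banach space of $C^1$ maps $K^p\times K\to V$. We denote the last variable by $h$, and think of it as the position along an orbit. For $y\in\K^0(V)$ and $c\in\K^1(V)$, set
\begin{align*}
(\partial y)(k,h)&=\rho_k^{-1}y(kh)-y(h),\\
(\partial c)(k,k',h)&=\rho_{k'}^{-1}c(k,k'h)+c(k',h)-c(kk',h),\\
(\Pi y)(h)&=\int_K\rho_k^{-1}y(kh)\,dk.
\end{align*}
Let $I:\K^{p+1}\to\K^p$ be integration over the first variable. The operator $\Pi$ is a projector onto $\ker\partial\subset\K^0$. Invariance of the Haar measure gives
\begin{equation}\label{eq:homotopy}
I\partial c=c+\partial Ic\qquad(c\in\K^1).
\end{equation}
We use the same notation for $\g$-valued maps, with $A$ in place of $\rho$. We regard $\K^0$ as the subspace of $\K^1$ of maps independent of the first variable.

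Our unknowns are small elements $u\in\K^0(V)$ and $a\in\K^1(\g)$. We associate to them the \emph{error} $e\in\K^1(V)$ and the \emph{curvature} $b\in\K^2(\g)$:
\begin{align*}
e(k,h)&=\rho_k^{-1}\Big(u(kh)-S(k,a(k,h))(u(h))\Big),\\
b(k,k',h)&=B\big(k,k',a(kk',h),a(k,k'h),a(k',h),u(h)\big).
\end{align*}
We also associate to them operators $L$ on $\K^0(\g)$ and $L'$ on $\K^0(V)$:
\begin{align*}
(L\beta)(h)&=\int_KC(k,a(k,h),u(h))\,\beta(kh)\,dk,\\
(L'y)(h)&=\int_KDS(k,a(k,h))(u(h))^{-1}\,y(kh)\,dk.
\end{align*}
Both equal $\Pi$ when $(u,a)=0$. The spectrum of $\Pi$ is contained in $\{0,1\}$. So for $(u,a)$ small we can form the spectral projector
\begin{equation}\label{eq:Riesz}
\Pi_L=\frac{1}{2\pi i}\oint_{|z-1|=1/2}(z-L)^{-1}\,dz,
\end{equation}
and likewise $\Pi_{L'}$. These are real projectors. They depend smoothly on $(u,a)$ and equal $\Pi$ at the origin. All these operators also act on continuous maps, and the same statements hold there for the supremum norm.

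\subsection{The averaged system}\label{ssec:system}
Let $\Z=\{a\in\K^1(\g):\partial Ia=0\}$, which is a closed subspace. Define $\E=(\E_1,\E_2)$ near the origin of $\K^0(V)\times\Z$ by
\begin{align*}
\E_1(u,a)(h)&=\int_K\rho_k^{-1}S(k,a(k,h))(u(h))\,dk,\\
\E_2(u,a)&=Ib-I^2b+\Pi\,\Pi_LI^2b.
\end{align*}
Since $I\E_2=\Pi\,\Pi_LI^2b$ lies in $\ker\partial$, the map $\E_2$ takes values in $\Z$. It would be simpler to ask for $Ib=0$, but that equation is overdetermined.

\begin{lemma}\label{lem:IFT}
The map $\E$ is a smooth local diffeomorphism of $\K^0(V)\times\Z$ fixing the origin.
\end{lemma}
\begin{proof}
Left composition with a fixed smooth map is a smooth operation on $C^1$ maps from a compact manifold. The map $\E$ is built from such operations, from bounded linear and bilinear maps, and from \eqref{eq:Riesz}. Hence it is smooth, and clearly $\E(0)=0$.

Because $S(k,a)(0)=0$, we have $D\E_1(0)(\dot u,\dot a)=\dot u$. In the direction $(0,\dot a)$, equation \eqref{eq:Blin} gives $\dot b=-\partial\dot a$. For $\dot a\in\Z$, equation \eqref{eq:homotopy} then gives $I\dot b=-\dot a$. The derivative of $\Pi_L$ does not contribute, since $b=0$ at the origin. Therefore
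\[
D\E_2(0)(0,\dot a)=-\dot a+I\dot a-\Pi I\dot a=-\dot a.
\]
So $D\E(0)$ is triangular and invertible.
\end{proof}

For $v\in V$, let $\bar v(h)=\rho_hv$, and note that $\partial\bar v=0$. For $v$ small, define
\[
(u_v,a_v)=\E^{-1}(\bar v,0).
\]
This depends smoothly on $v$. Its norm is $O(|v|)$, and $u_v=\bar v+O(|v|^2)$.

The map $\E$ commutes with right translations in the variable $h$, which are isometries. By uniqueness, $u_{\rho_kv}(h)=u_v(hk)$. Consequently,
\begin{equation}\label{eq:psi}
\psi(v):=u_v(1)\qquad\text{satisfies}\qquad\psi(\rho_kv)=u_v(k),\quad\psi(0)=0,\quad D\psi(0)=1.
\end{equation}

\subsection{Vanishing of the error}\label{ssec:error}

\begin{proposition}\label{prop:error}
For $v$ small, the error $e$ of $(u_v,a_v)$ is zero.
\end{proposition}
\begin{proof}
We drop the subscript $v$, and put $\delta=|v|$ and $\eta=\sup|e|$. All estimates are in the supremum norm, with constants independent of $v$. Note that $u$, $a$ and $b$ are $O(\delta)$. We will show that $\eta=O(\delta\eta)$, which forces $\eta=0$ for small $\delta$.

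\emph{Step 1: the equations.} The equation $\E_1=\bar v$ says that $Ie=\Pi u-\bar v$. Hence
\begin{equation}\label{eq:Ie}
\Pi Ie=Ie\qquad\text{and, by \eqref{eq:homotopy},}\qquad I\partial e=e.
\end{equation}
Put $\beta=I^2b$. Applying $I$ to $\E_2=0$ gives $\Pi\,\Pi_L\beta=0$, and then $Ib=\beta$. Since $\Pi_L$ is a projector, $\Pi_L\beta=(\Pi_L-\Pi)\Pi_L\beta$, and $\Pi_L-\Pi=O(\delta)$. We conclude that
\begin{equation}\label{eq:beta}
Ib(k',h)=\beta(h),\qquad\Pi_L\beta=0.
\end{equation}

\emph{Step 2: the curvature controls $\partial e$.} Fix $k,k',h$ and put $x=u(h)$. Write
\[
S_0=S(kk',a(kk',h)),\qquad S_1=S(k,a(k,k'h)),\qquad S_2=S(k',a(k',h)).
\]
On a ball of radius $O(\delta)$ we have $DS_1=\rho_k+O(\delta)$ and $DS_2=\rho_{k'}+O(\delta)$. The definition of $e$ gives
\begin{align*}
u(kk'h)&=S_1\big(S_2(x)+\rho_{k'}e(k',h)\big)+\rho_ke(k,k'h)\\
&=S_1S_2(x)+\rho_{kk'}e(k',h)+\rho_ke(k,k'h)+O(\delta\eta).
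\end{align*}
It also gives $u(kk'h)=S_0(x)+\rho_{kk'}e(kk',h)$, and $S_0(x)=S_1S_2\varphi_b(x)$ by \eqref{eq:B}. Comparing the two expressions,
\[
\rho_{kk'}^{-1}\big(S_1S_2\varphi_b(x)-S_1S_2(x)\big)=\partial e(k,k',h)+O(\delta\eta).
\]
By the mean value formula and \eqref{eq:period}, the left-hand side is $(1+O(\delta))X(x)b$. Since $\partial e=O(\eta)$, we obtain
\begin{equation}\label{eq:Bianchi}
X(u(h))\,b(k,k',h)=\partial e(k,k',h)+O(\delta\eta).
\end{equation}

\emph{Step 3: averaging.} Let $\mathsf X$ be the operator $(\mathsf X\beta)(h)=X(u(h))\beta(h)$, and put $y=\mathsf X\beta$. Integrate \eqref{eq:Bianchi} over $k$, noting that $u(h)$ does not depend on $k$. By \eqref{eq:Ie} and \eqref{eq:beta},
\begin{equation}\label{eq:ey}
y(h)=e(k',h)+O(\delta\eta)\qquad\text{for all }k',h.
\end{equation}
In particular $y=O(\eta)$. Integrating over $k'$ gives $y=Ie+O(\delta\eta)$. So by \eqref{eq:Ie},
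\begin{equation}\label{eq:invariant}
y=\Pi y+O(\delta\eta).
\end{equation}

\emph{Step 4: the invariant part.} By \eqref{eq:C}, the operator $\mathsf XL$ is obtained from $L'\mathsf X$ by replacing $X(u(kh))$ with $X\big(S(k,a(k,h))(u(h))\big)$. The two arguments differ by $\rho_ke(k,h)$. Hence $\mathsf XL-L'\mathsf X=O(\eta)$ in operator norm. The resolvents are uniformly bounded on the circle in \eqref{eq:Riesz}, and
\[
\mathsf X(z-L)^{-1}-(z-L')^{-1}\mathsf X=(z-L')^{-1}(\mathsf XL-L'\mathsf X)(z-L)^{-1}.
\]
Thus $\mathsf X\Pi_L-\Pi_{L'}\mathsf X=O(\eta)$. Apply this to $\beta$, which is $O(\delta)$ and is killed by $\Pi_L$. We get $\Pi_{L'}y=O(\delta\eta)$. Since $\Pi_{L'}-\Pi=O(\delta)$ and $y=O(\eta)$, it follows that $\Pi y=O(\delta\eta)$.

Together with \eqref{eq:invariant} and \eqref{eq:ey}, this gives $\eta=O(\delta\eta)$.
\end{proof}

\subsection{End of the argument}
Evaluate the identity $e=0$ at $h=1$ and use \eqref{eq:psi}. This gives \eqref{eq:goal} with $a(k,v)=a_v(k,1)$. In other words,
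\[
\lambda_k=s_k\circ\Exp(c_k),\qquad c_k(x)=a_{\psi^{-1}(x)}(k,1).
\]
Each $c_k$ is smooth and vanishes at $0$. Hence $\lambda_k\in\Sym(\tau)$ and $[\lambda_k]=\theta(k)$.

The map $x\mapsto(k\mapsto c_k(x))$ is smooth into $C^1(K,\g)$. So for $\xi\in\Lie(K)$, the derivative $\partial_\xi c$ at $k=1$ exists and is smooth in $x$. Put $x'=\Exp(c_1)(x)$, so that $s_1(x')=\lambda_1(x)=x$. By the chain rule and \eqref{eq:J},
\[
Y_\xi(x)=(\partial_\xi s)(x')+Ds_1(x')\,X(x')\,J(c_1(x),x)\,\partial_\xi c(x).
\]
By \eqref{eq:admissible} for $s$, each term is $X(x)$ applied to a smooth function of $x$. Thus $Y_\xi\in\tau$.

Finally, $\lambda_{\exp(\xi)k}$ is the composite of $\lambda_k$ with the time-one flow of $Y_\xi$, and $Y_\xi$ is linear in $\xi$. So $\lambda$ is admissible by Lemma \ref{lem:flow}. The class of $Y_\xi$ is $d\theta(\xi)$ by Remark \ref{rem:intrinsic}. This proves Theorem \ref{thm:lift}.\hfill$\square$

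\section{Representations and normal forms}\label{sec:normal}
We now combine Theorems \ref{thm:RH} and \ref{thm:lift}. We will use the Cartan--Iwasawa--Malcev theorem \cite[Ch.~XV, Thm.~3.1]{Hoc65}: a Lie group $H$ with finitely many components has a maximal compact subgroup $K$, every compact subgroup is conjugate into $K$, the quotient $H/K$ is diffeomorphic to a Euclidean space $\rr^n$, and $H$ is diffeomorphic to $K\times\rr^n$.

\subsection{Classification by the outer holonomy}

\begin{theorem}\label{thm:sharp}
For a transverse model $\tau$, the following are equivalent:
\begin{enumerate}
\item $\tau$ contains no non-zero periodic vector field.
\item $G(\tau)^0$ is contractible.
\item For every connected $W$, the outer holonomy is a bijection from isomorphism classes of germs along $W$ with model $\tau$ to $\Hom(\pi_1(W),\Out(\tau))/\Out(\tau)$.
\item Every germ along $S^2$ or $S^4$ with model $\tau$ is isomorphic to the product.
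\end{enumerate}
\end{theorem}
\begin{proof}
Let $K$ be a maximal compact subgroup of $G^0$. It is connected, and (2) holds if and only if $K$ is trivial.

$(1)\Leftrightarrow(2)$. If $K$ is non-trivial, it contains a circle. Theorem \ref{thm:lift} lifts the circle to a non-zero periodic element of $\tau$. Conversely, the flow $\phi_t$ of a periodic $Y\in\tau$ defines a smooth homomorphism $S^1\to G^0$. If $K$ is trivial then so is this homomorphism, and hence $D\phi_t(0)=1$. As observed at the start of Section \ref{sec:examples}, this implies $Y=0$.

$(2)\Rightarrow(3)$. The group $G^0$ is diffeomorphic to $\rr^n$, so the sheaf of smooth $G^0$-valued maps has the extension property. It is the kernel of the map from $\G$ onto the sheaf of locally constant $\Out(\tau)$-valued maps. By Lemma \ref{lem:lifting}, isomorphism classes of principal $G$-bundles correspond to those of principal $\Out(\tau)$-coverings. The latter are classified by their monodromy. Now apply Theorem \ref{thm:RH}.

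$(3)\Rightarrow(4)$. These spheres are simply connected.

$(4)\Rightarrow(2)$. A non-trivial compact connected Lie group has $\pi_1\neq0$ or $\pi_3\neq0$. So if $K$ is non-trivial, clutching gives a non-trivial principal $G$-bundle over $S^2$ or $S^4$. By Theorem \ref{thm:RH}, it is the holonomy bundle of a germ which is not a product.
\end{proof}

\subsection{Linear transition functions}
Let a compact Lie group $K$ act linearly on $V$. Suppose that the action preserves a transverse model $\tau'$ and has its generators in $\tau'$. For a principal $K$-bundle $Q\to W$, the vector bundle $(Q\times V)/K$ carries a germ of singular foliation, whose transverse charts include the linear trivialisations coming from $Q$. We denote it by $Q\times_K(V,\tau')$. If $\tau'$ is generated by the action, we write $Q\times_KV$ and call it the \textbf{linear model}.

\begin{proposition}\label{prop:reduction}
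Suppose that $P(\ff)$ has a reduction $Q$ to a compact subgroup $K\subset G$. Let $\psi$ be given by Theorem \ref{thm:lift} for the inclusion of $K$. Then $\ff$ is isomorphic to $Q\times_K(V,\psi^*\tau)$.
\end{proposition}
\begin{proof}
Let $\kappa_{ij}$ be a cocycle for $Q$, and let $\ell_i=\varrho(\kappa_{ij})\ell_j$ be the corresponding linear trivialisations. The maps $f_i=\psi\circ\ell_i$ are transverse charts, with model $\tau$, for $Q\times_K(V,\psi^*\tau)$. They satisfy $f_i=\lambda_{\kappa_{ij}}\cdot f_j$. By \eqref{eq:transition}, the holonomy bundle of this foliation has cocycle $\kappa_{ij}$, so it is isomorphic to $P(\ff)$. Now apply Theorem \ref{thm:RH}.
\end{proof}

Let $P_0$ be a connected component of $P(\ff)$. Its stabiliser is the holonomy group $H$. This is an open subgroup of $G$, the quotient $H/G^0$ is the image of the outer holonomy, and $P_0\to W$ is a principal $H$-bundle.

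\begin{corollary}\label{cor:finite}
Suppose that the outer holonomy has finite image, as happens when $\pi_1(W)$ is finite. Let $K$ be a maximal compact subgroup of $H$. Then $\ff$ is isomorphic to $Q\times_K(V,\tau')$ for a principal $K$-bundle $Q$ and a model $\tau'$ diffeomorphic to $\tau$.
\end{corollary}
\begin{proof}
Since $H/K$ is contractible, $P_0$ reduces to $K$. Apply Proposition \ref{prop:reduction}.
\end{proof}

\subsection{Reeb stability}

\begin{theorem}\label{thm:Reeb}
Let $W$ be an embedded leaf of a smooth singular foliation $\ff$. The following are equivalent:
\begin{enumerate}
\item The holonomy group $H$ is compact.
\item The germ of $\ff$ along $W$ is isomorphic to a linear model $Q\times_KV$ with $K$ compact.
\end{enumerate}
In this case one can take $K=H$ and $Q=P_0$. If $W$ is also compact, it has arbitrarily small saturated neighbourhoods.
\end{theorem}
\begin{proof}
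Assume (1), and apply Proposition \ref{prop:reduction} with $K=H$ and $Q=P_0$. Since $H$ is open in $G$, the classes of the generators $Y_\xi$ span $\tau/\m\tau$. By Nakayama's lemma, the $Y_\xi$ generate $\tau$. Thus $\psi^*\tau$ is generated by the linear action, which proves (2).

Assume (2), and use the transverse model generated by the action of $K$. The induced homomorphism $K\to G$ is surjective on Lie algebras, so its image is a compact open subgroup. The bundle $P(\ff)$ reduces to this image. Up to conjugation, $H$ is therefore an open subgroup of a compact group, and hence is compact.

For the last claim, choose an $H$-invariant inner product on $V$. The linear model is tangent to the sphere bundles. If $W$ is compact, the disc bundles of small radius are saturated and form a basis of neighbourhoods of $W$.
\end{proof}

\begin{remark}\label{rem:AS}
By the injectivity theorem of \cite{AZ14}, an arrow of the holonomy groupoid of \cite{AS09} is determined by its holonomy transformation. Over $W$, these transformations are the ones induced by composites of flows in $\ff$. Such flows preserve $P_0$ and act transitively on it. This identifies the isotropy group of the holonomy groupoid with $H$. None of our proofs use this identification.
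\end{remark}

\begin{corollary}\label{cor:Levi}
Let $\mathfrak{k}\subset\g$ be a compact semisimple subalgebra. In suitable smooth coordinates, $\tau$ contains a Lie algebra of linear vector fields which projects isomorphically onto $\mathfrak{k}$.

If $\g$ itself is compact semisimple, then $\tau$ is generated by linear vector fields in these coordinates. If in addition $\pi_1(W)$ is finite, every germ along $W$ with transverse model $\tau$ is isomorphic to its linear model.
\end{corollary}
\begin{proof}
The simply connected group $K$ integrating $\mathfrak{k}\subset\Lie(G)$ is compact, and the inclusion integrates to a homomorphism $K\to G$. The first claim follows from Theorem \ref{thm:lift}, and the second from Nakayama's lemma. When $\mathfrak{k}=\g$, the group $G^0$ is the image of $K$ and so is compact. If $\pi_1(W)$ is finite, then $H$ is compact as well, and Theorem \ref{thm:Reeb} applies.
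\end{proof}

\appendix
\section{Sheaves of groups}\label{sec:sheaves}
We collect here the standard sheaf-theoretic arguments used in the text. A continuous section of a sheaf of sets over a subset of a metrisable space extends to an open neighbourhood of that subset \cite[Ch.~II, Thm.~3.3.1]{God58}. In particular, germs along open subsets of a submanifold $W$ form a sheaf on $W$.

A sheaf of sets $\N$ on a manifold has the \textbf{extension property} if, for every open set $U$ and every compact set $Z\subset U$ (possibly empty), each section over $Z$ extends to $U$.

\begin{lemma}\label{lem:section}
A sheaf of sets $\Sh$ on a manifold which is locally isomorphic to a sheaf $\N$ with the extension property has a global section.
\end{lemma}
\begin{proof}
Choose a locally finite cover by compact sets $Z_1,Z_2,\dots$, each contained in an open set on which $\Sh\cong\N$. Suppose that a section has been defined over $D=Z_1\cup\dots\cup Z_{j-1}$. Its restriction to the compact set $D\cap Z_j$ extends to $Z_j$, so the section extends to $D\cup Z_j$. By induction we obtain a section which is continuous on each $Z_j$. It is continuous because the cover is closed and locally finite.
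\end{proof}

\begin{lemma}\label{lem:lifting}
Let $q:\A\to\G$ be a morphism of sheaves of groups on a manifold. Suppose that $q$ is surjective on stalks and that its kernel $\N$ has the extension property. Let $\{U_i\}$ be a countable open cover.
\begin{enumerate}
\item Every section of $\G$ lifts to a section of $\A$.
\item Every $\G$-valued cocycle $\gamma_{ij}$ on $\{U_i\}$ lifts to an $\A$-valued cocycle.
\item Let $g_{ij}$ and $g_{ij}'$ be $\A$-valued cocycles with $q(g_{ij}')=\gamma_i\,q(g_{ij})\,\gamma_j^{-1}$. Then the $\gamma_i$ have lifts $h_i$ with $g_{ij}'h_j=h_ig_{ij}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sheaf of lifts of a given section is locally isomorphic to $\N$. Apply Lemma \ref{lem:section}.

(2) Suppose that a cocycle $g_{ij}$ lifting $\gamma_{ij}$ has been found for $i,j<n$. On $U_n\cap\bigcup_{i<n}U_i$, consider the sheaf whose sections over $O$ are the tuples $h_i\in\A(O\cap U_i)$, for $i<n$, with
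\[
q(h_i)=\gamma_{in},\qquad h_i=g_{ij}h_j.
\]
For $O\subset U_j$, such a tuple is the same as a single lift $h_j$ of $\gamma_{jn}$. So this sheaf is locally isomorphic to $\N$, and it has a global section. Set $g_{in}=h_i$, $g_{ni}=h_i^{-1}$ and $g_{nn}=1$, and continue by induction.

(3) Consider the sheaf whose sections over $O$ are the tuples $h_i\in\A(O\cap U_i)$ with $q(h_i)=\gamma_i$ and $g_{ij}'h_j=h_ig_{ij}$. For $O\subset U_j$, such a tuple is again the same as a single lift of $\gamma_j$. Apply Lemma \ref{lem:section}.
\end{proof}

\end{document}
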